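\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\BSD}{\mathrm{BSD}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\len}{length}

\begin{document}

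\title[Refined BSD over abelian fields]{On the refined Birch and Swinnerton-Dyer Conjecture for abelian extensions of $\QQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an elliptic curve over $\QQ$ and $F$ a real abelian field with $L(A_F,1)\neq 0$. We prove that the refined Birch and Swinnerton-Dyer Conjecture of Burns and Macias Castillo for $A$ and $F/\QQ$ is equivalent to the classical conjecture for $A$ over $F$. The equivalence holds at every prime, including $2$, with no hypothesis on reduction, torsion or Galois image. Combined with the recently announced Birch and Swinnerton-Dyer formula over $\QQ$, it proves the refined conjecture in full when $F$ is multiquadratic, and its $p$-component when $F$ has $p$-power degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The aim of this article}

\subsubsection{}
Let $A$ be an abelian variety over a number field $k$ and $F/k$ a finite Galois extension of group $G$. Burns and Macias Castillo \cite[Conj. 3.3]{BMC} have formulated a refinement $\BSD(A_{F/k})$ of the Birch and Swinnerton-Dyer Conjecture. Its main assertion, $\BSD(A_{F/k})$(iv), is an equality in $K_0(\ZZ[G],\RR[G])$. This equality has a component $\BSD_p(A_{F/k})$(iv) at each prime $p$, and it amounts to the equivariant Tamagawa number conjecture of Burns and Flach \cite{BF} for the pair $(h^1(A_F)(1),\ZZ[G])$. When $p$ divides $|G|$ it predicts congruences between the leading terms of the twists of $L(A,z)$.

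We consider the case that $k=\QQ$, $A$ is an elliptic curve, $G$ is abelian and $L(A_F,1)\neq 0$. Kato \cite[Cor. 14.3]{Kato} has shown that $A(F)$ and the Tate-Shafarevich group of $A$ over $F$ are then finite. Since $G$ has no symplectic irreducible character, only assertion (iv) remains to be proved.

\subsubsection{}
Individual $p$-components have been proved in many cases. Bley \cite{Bley} and Burns and Macias Castillo \cite[\S11]{BMC} use modular symbols to treat infinite families of fields. The equivariant theory of Euler systems, developed by Burns, Sakamoto and Sano \cite{BSS}, Kataoka \cite{Kataoka} and Bullach and Burns \cite{BB}, gives one inclusion of the conjecture for general $F$. Castella and Sano \cite{CS} study the analogous question for Heegner points.

As far as we know, all of the general results require $p$ to be odd and the image of Galois on the $p$-adic Tate module to be large. To prove the conjecture itself for a given pair $(A,F)$ one cannot choose $p$. For a multiquadratic field, for example, all of the predicted congruences are at $p=2$. Our aim is to treat every curve and every prime, and so to prove complete cases of the conjecture.

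\subsection{The main contents}

\subsubsection{}
At the prime $2$ we use the following condition.
\begin{itemize}
\item[(R)] Either $F$ is totally real, or $A$ has negative discriminant and no rational point of order two.
\end{itemize}

\begin{theorem}\label{main}
Let $A$ be an elliptic curve over $\QQ$, $F$ a finite abelian extension of $\QQ$ with $L(A_F,1)\neq0$, and $p$ a prime. If $p=2$, assume {\rm (R)}. Write $F'$ for the largest subfield of $F$ of degree prime to $p$. Then the following are equivalent.
\begin{itemize}
\item[(i)] $\BSD_p(A_{F/\QQ})${\rm (iv)}.
\item[(ii)] The $p$-part of the Birch and Swinnerton-Dyer formula for $A$ over $F$.
\item[(iii)] The $p$-part of the Birch and Swinnerton-Dyer formula for $A$ over $F'$.
\end{itemize}
In particular, under {\rm (R)} the conjecture $\BSD(A_{F/\QQ})$ is equivalent to the classical conjecture for $A$ over $F$.
\end{theorem}

The proof of this theorem uses only published results. For the next two statements we also use the following case of the main theorem of the preprint \cite{OA}.
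\begin{itemize}
\item[($*$)] If $B$ is an elliptic curve over $\QQ$ with $L(B,1)\neq0$, then the Birch and Swinnerton-Dyer formula holds for $B$ over $\QQ$.
\end{itemize}

\begin{corollary}\label{cor1}
Assume $(*)$, and let $A$ and $F$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] If $F$ is multiquadratic and {\rm (R)} holds, then $\BSD(A_{F/\QQ})$ is valid.
\item[(ii)] Suppose that $G$ is the product of a $p$-group and a group of exponent at most two, and that {\rm (R)} holds if $p=2$. Then $\BSD_p(A_{F/\QQ})${\rm (iv)} is valid, and so is the $p$-part of the Birch and Swinnerton-Dyer formula for $A$ over $F$.
\end{itemize}
\end{corollary}

\begin{corollary}\label{cor2}
Assume $(*)$. Let $A$ be an elliptic curve over $\QQ$, $p$ a prime, and $\eta$ a Dirichlet character with $\eta^2=1$ and $L(A,\eta,1)\neq 0$. Let $\chi$ be a Dirichlet character for which $\chi\eta$ is even and of $p$-power order. Then $L(A,\chi,1)\neq0$ if and only if the $\chi$-part of the $p$-primary Selmer group of $A$, over the field cut out by $\chi$, is finite.
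\end{corollary}

\begin{remark}
Suppose that $L(A,1)\neq0$ and $A(\QQ)[2]=0$. Then Corollary \ref{cor1}(i) applies to real fields of arbitrarily large degree, by an argument in the style of \cite{KN}. Given one such field $F$, choose $r$ large primes $q\equiv1 \pmod 4$ for which $a_q$ is odd. The product of the Mazur-Tate elements of the twists of $A$ by the characters of $G$, each cleared of a fixed denominator, gives an element $\vartheta$ of $\ZZ_2[(\ZZ/2)^r]$. Its augmentation is non-zero, of valuation independent of $r$, while $\sum_\chi\chi(\vartheta)$ is divisible by $2^r$. For large $r$ there is therefore a character $\chi\neq1$ with $\chi(\vartheta)\neq0$, and we adjoin its quadratic field to $F$.
\end{remark}

\begin{remark}
We do not prove the conjecture for fields over which $A$ has positive rank, or for non-abelian extensions. If $p=2$ and (R) fails, then our argument gives Theorem \ref{main} only after replacing $\ZZ_2[G]$ by the order $\ZZ_2[G][(1+\tau)/2]$, where $\tau$ is complex conjugation.
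\end{remark}

\subsubsection{}
The main step is Theorem \ref{integral}, which asserts that Kato's zeta element lies in the determinant of equivariant Galois cohomology. Earlier results of this kind rest on Kolyvagin's derivative construction, and this is the source of their hypotheses on $p$.

We argue differently. The containment can be tested at primes of height one, and it is easy at any such prime where the second cohomology group vanishes. In \S\ref{aux} we adjoin variables to the Iwasawa algebra by patching over tamely ramified extensions. In \S\ref{heights} we show that the auxiliary primes can be chosen to make certain height pairings non-zero. In \S\ref{proof} we deduce that the support of the second cohomology group can always be moved into codimension two.

The patching method is that of Taylor and Wiles \cite{TW}, applied to complexes as in \cite{CG}. Tame variables have been used in the study of Euler systems by Sweeting \cite{Sw} and of $L$-values by Kriz and Nordentoft \cite{KN}. The pairings are cohomological forms of those of Mazur and Tate \cite{MT}, viewed as Bockstein maps following Nekov\'a\v r \cite[\S11]{Nek}.

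\subsection{General notation}

We fix $A$, with conductor $N$ and newform $f$, and a prime $p$. We fix $\QQ^c\subset\CC$ and write $\tau$ for complex conjugation. For a Galois module $X$ we write $X^\vee$ for the Pontryagin dual and set $X^\dagger:=X^\vee(1)$. Linear duals are denoted by $X^*$, and the total quotient ring of a ring $R$ by $Q(R)$.

For a finite set of primes $\Sigma$ we write $\ZZ_\Sigma$ for the ring of $\Sigma$-integers. We write $R\Gamma_c(\ZZ_\Sigma,X)$ for the mapping fibre of the localisation map from $R\Gamma(\ZZ_\Sigma,X)$ to $\bigoplus_{v\in\Sigma\cup\{\infty\}}R\Gamma(\QQ_v,X)$. The complex $R\Gamma_{c,f}(\ZZ_\Sigma,X)$ is defined in the same way, omitting $\infty$.

We write $T$ for the Galois-stable lattice $V_{\ZZ_p}(f)(1)$ of \cite[\S8.3]{Kato} in $V:=V_p(A)$. The image $J$ of $G_{\QQ^{\ab}}$ in $\mathrm{GL}(V)$ is either open in $\mathrm{SL}(V)$, by Serre \cite{Serre}, or, if $A$ has complex multiplication, open in a one-dimensional torus of $\mathrm{SL}(V)$. In both cases $H^i(J,V)=0$ for all $i$. Hence
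\begin{equation}\label{J}
H^0(J,T/p^n)\text{ and }H^1(J,T/p^n)\text{ have order bounded independently of }n.
\end{equation}
We fix an element $g_0$ of $G_{\QQ^{\ab}}$ which moves some $p$-power root of $p$ and satisfies
\[ \delta_0:=\det(1-g_0\mid V)\neq0.\]
This is possible because each condition excludes only a nowhere dense closed set.

\section{Zeta elements and refined BSD}

\subsection{The complexes}\label{complexes}

Let $\Sigma$ be a finite set of primes that contains the divisors of $pN$. Let $L/\QQ$ be an abelian extension unramified outside $\Sigma\cup\{\infty\}$, whose Galois group is finite or has an open subgroup isomorphic to $\ZZ_p$. Set $\Lambda:=\ZZ_p[[\Gal(L/\QQ)]]$. For a $\Lambda$-module $B$ we set $T_B:=T\otimes_{\ZZ_p}B$, where $\sigma\in G_\QQ$ acts on $B$ through $\sigma^{-1}$. We define
\begin{align*}
C_\Lambda&:=R\Hom_\Lambda\bigl(R\Gamma_c(\ZZ_\Sigma,T_\Lambda^*(1)),\Lambda\bigr)[-3],\\
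M_\Lambda&:=H^1_{c,f}(\ZZ_\Sigma,T_\Lambda^\dagger)^\vee,\qquad
Y_\Lambda:=T_\Lambda(-1)/(\tau-1)T_\Lambda(-1).
\end{align*}
The following facts hold for every $p$. They follow from \cite[Prop. 1.6.5]{FK}, Poitou-Tate duality and the Euler characteristic formula.

\begin{itemize}
\item[(C$_1$)] The complex $C_\Lambda$ is represented by finitely generated projective modules in degrees $0,1,2$, has Euler characteristic zero, and commutes with base change. One has $H^1(C_\Lambda)=H^1(\ZZ_\Sigma,T_\Lambda)$. For finite $B$, the group $H^i(C_\Lambda\otimes^{\mathbb L}_\Lambda B)$ is dual to $H^{3-i}_c(\ZZ_\Sigma,T_B^\dagger)$.
\item[(C$_2$)] There is an exact sequence $M_\Lambda\to H^2(C_\Lambda)\to Y_\Lambda\to0$. For finite $B$, the module $M_\Lambda\otimes_\Lambda B$ is dual to $H^1_{c,f}(\ZZ_\Sigma,T_B^\dagger)$.
\item[(C$_3$)] At a prime outside the support of the coinvariants $(T_\Lambda^*)_{G_\QQ}$, the complex $C_\Lambda$ is represented by a square matrix $\phi$ in degrees one and two. These coinvariants are killed by $\delta_0$.
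\end{itemize}

The $\Lambda[1/p]$-module $Y_\Lambda[1/p]$ is free of rank one. We say that $C_\Lambda$ is \emph{regular} at a prime $\fp\not\ni p$ if $H^2(C_\Lambda)_\fp\to Y_{\Lambda,\fp}$ is bijective. In this case passage to cohomology identifies $\Det^{-1}(C_\Lambda)_\fp$ with $\Hom(Y_{\Lambda,\fp},H^1(C_\Lambda)_\fp)$.

Suppose that $C_\Lambda$ is regular at all minimal primes, and let $b$ be a basis of $\Det^{-1}(C_\Lambda)$. We regard $b$ as an isomorphism
\[ b:Y_\Lambda\otimes Q(\Lambda)=H^2(C_\Lambda)\otimes Q(\Lambda)\longrightarrow H^1(C_\Lambda)\otimes Q(\Lambda).\]
If $C_\Lambda$ is represented at a prime $\fp$ by a square matrix $\phi$, then
\begin{equation}\label{adj}
b=\adj(\phi):\mathrm{cok}(\phi)\to\ker(\phi)\quad\text{up to a unit of }\Lambda_\fp ,
\end{equation}
where $\adj(\phi)$ is the adjugate matrix. This can be checked over a field and for a diagonal matrix, where it is clear.

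\subsection{Kato's zeta elements}\label{kato}

Let $L$ be a subfield of $\QQ(\mu_{m'p^\infty})$ that contains $\QQ(\mu_{p^\infty})$, and let $\Sigma$ be the set of prime divisors of $m'pN$. We use the following results of \cite{Kato}.

\begin{itemize}
\item[(K$_1$)] The $\Lambda$-module $M_\Lambda$ is torsion, and $H^1(\ZZ_\Sigma,T_\Lambda)$ is torsion-free of rank one.
\item[(K$_2$)] There is a unique homomorphism $Z_\Lambda:Y_\Lambda\to H^1(\ZZ_\Sigma,T_\Lambda)[1/p]$ with the following property. Let $y\in H^1(A(\CC),\ZZ)\subset V(-1)$ and let $L'\subset L$ be finite over $\QQ$. Then the image $\omega$ of $Z_\Lambda(y\otimes1)$ under the dual exponential map for $L'$ lies in $L'\otimes H^0(A,\Omega^1)$, and
\[ \sum_{\sigma\in\Gal(L'/\QQ)}\chi(\sigma)\,\mathrm{per}(\sigma\omega)^{\pm}=L_\Sigma(A,\chi,1)\cdot y^{\pm}\]
for every character $\chi$ of $\Gal(L'/\QQ)$. Here $\pm$ is the sign of $\chi$, per is the period map, and $Z_\Lambda$ is extended linearly to $Y_\Lambda[1/p]$.
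\item[(K$_3$)] Let $c>1$ be prime to $6m'pN$ and congruent to $1$ modulo $N$, and set $\mu:=(c^2-c\sigma_c)^2$. Then $\mu Z_\Lambda(Y_\Lambda)\subset H^1(\ZZ_\Sigma,T_\Lambda)$.
\item[(K$_4$)] Let $\chi$ be a character of the torsion subgroup of $\Gal(L/\QQ)$. Then, after inverting $p$, the $\chi$-component of $Z_\Lambda$ is divisible by the product of the Euler factors of the corresponding twist of $f$ at the primes in $\Sigma\setminus\{p\}$.
\end{itemize}

Statements (K$_1$), (K$_2$) and (K$_4$) are Theorems 12.4 and 12.5(1) of \cite{Kato}, applied to the twists of $f$. The map $Z_\Lambda$ is obtained by multiplying Kato's maps by the missing Euler factors, and its uniqueness follows from (K$_1$) and Rohrlich's theorem \cite{Roh}. For (K$_3$) one uses the integral classes attached to elements $\xi$ of $\mathrm{SL}_2(\ZZ)$ in \cite[(8.1.3), Prop. 8.12]{Kato}. By Theorems 6.6 and 9.7 of loc.\ cit.\ they are the images under $\mu Z_\Lambda$ of the Manin symbols, and by Theorem 13.6 these symbols generate $T(-1)$. None of these results restricts $A$ or $p$. The only property of $\mu$ that we need is that it is not a zero-divisor modulo $p$.

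By uniqueness, $Z_\Lambda$ is compatible with change of $L$. For the same reason, adding a prime $q$ to $\Sigma$ multiplies $Z_\Lambda$ by
\begin{equation}\label{euler}
E_q:=\det(1-\Fr_q\mid T_\Lambda(-1)).
\end{equation}

\subsection{Statement of the main result}

We fix a multiple $m$ of $4p$ and write $S$ for the set of prime divisors of $mN$. We write
\[\Gal(\QQ(\mu_{mp^\infty})/\QQ)=\Delta\times\Gamma\]
with $\Delta$ finite and $\Gamma\cong\ZZ_p$ topologically generated by $\gamma$, and set $R_0:=\ZZ_p[[\Delta\times\Gamma]]$. By (K$_1$), the complex $C_{R_0}$ is regular at all minimal primes. We can therefore define $u_0\in Q(R_0)$, up to a unit of $R_0$, by
\[ Z_{R_0}=u_0\cdot b.\]

We say that we are in the \emph{split case} if $p=2$ and $T$ is not free over $\ZZ_2[\tau]$. Then $T$ is the direct sum of its two eigenlattices for $\tau$. For a flat $R_0$-algebra $R$ we set $\widetilde R:=R[(1+\tau)/2]$ in the split case, and $\widetilde R:=R$ otherwise.

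\begin{theorem}\label{integral}
For every $A$, $p$ and $m$, the element $u_0$ belongs to $\widetilde R_0$.
\end{theorem}

We prove this in \S\S\ref{aux}--\ref{proof}. First we deduce the results of the introduction.

\subsection{The proofs of Theorem \ref{main} and its corollaries}

We choose $m$ so that $F\subset\QQ(\mu_m)$.

\begin{lemma}\label{interpret}
\begin{itemize}
\item[(i)] Let $\chi$ be a character of $G$ for which the $\chi$-part of the $p$-primary Selmer group of $A_F$ is finite. Then $\chi(u_0)$ is well-defined, and it is non-zero if and only if $L(A,\chi,1)\neq0$.
\item[(ii)] If $L(A_F,1)\neq0$, then $\BSD_p(A_{F/\QQ})${\rm (iv)} holds if and only if the image $u_F$ of $u_0$ in $\QQ_p[G]^\times$ belongs to $\ZZ_p[G]^\times$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\Lambda=\ZZ_p[G]$. Then $\mathbf V:=T_\Lambda^*(1)[1/p]$ is the $p$-adic realisation of $h^1(A_F)(1)$. On the components where the Selmer group is finite, the finite support cohomology of $\mathbf V$ vanishes. On these components the triangles of \cite[(26)]{BF} identify $H^1_c(\ZZ_S,\mathbf V)$ with $H^0(\RR,\mathbf V)$. Together with the exponential map, they also identify $H^2_c(\ZZ_S,\mathbf V)$ with $\mathrm{Lie}(A)\otimes F\otimes\QQ_p$.

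Upon dualising, we find that $C_\Lambda$ is regular on these components and that the dual exponential map is bijective on $H^1(C_\Lambda)[1/p]$ there. By base change $C_{R_0}$ is also regular at $\chi$. Claim (i) now follows from (K$_2$).

For (ii) we use the equivalence with the equivariant Tamagawa number conjecture that is proved in \cite[Prop. A.1, Cor. A.2]{BMC}. That conjecture is independent of the choice of lattice \cite[\S3.4, Lem. 5]{BF}. In the present case it concerns the period isomorphism from the $\tau$-invariant Betti realisation to the tangent space, divided by the equivariant value $L_S(A_{F/\QQ},1)$. It asserts that this map corresponds, under the above identifications, to a basis of $\Det R\Gamma_c(\ZZ_S,T_\Lambda^*(1))$.

The inverse transpose of this map is the value $L_S(A_{F/\QQ},1)$ times the inverse of the period map on differentials. By (K$_2$) it corresponds to $Z_\Lambda$. The conjecture thus asserts that $Z_\Lambda=u_F\cdot b$ is a basis of $\Det^{-1}(C_\Lambda)$.
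\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $p=2$ and that $A$ has negative discriminant and no rational point of order two. Then all stable lattices in $V$ are homothetic and $\tau$ acts non-trivially on $T/2T$, so we are not in the split case. If instead $F$ is totally real, then $(1+\tau)/2$ maps to $1$ in $\QQ_p[G]$. In all cases Theorem \ref{integral} therefore gives
\[ u_F\in\ZZ_p[G].\]

An element of $\ZZ_p[G]$ is a unit if and only if its norm to $\ZZ_p$ is a unit. The conjecture is compatible with restriction to the trivial subgroup \cite[Rem. 3.9]{BMC}, so the norm of $u_F$ is a unit exactly when (ii) holds. Hence (i) and (ii) are equivalent. The kernel of $\ZZ_p[G]\to\ZZ_p[\Gal(F'/\QQ)]$ lies in the radical. So $u_F$ is a unit if and only if $u_{F'}$ is, and by the same argument this is equivalent to (iii).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
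In Corollary \ref{cor1}(ii) the field $F'$ is multiquadratic. The Weil restriction of $A_{F'}$ is thus isogenous to a product of quadratic twists of $A$, and $(*)$ applies to each of them. This verifies Theorem \ref{main}(iii). Corollary \ref{cor1}(i) follows by varying $p$.

In Corollary \ref{cor2} one implication is Kato's theorem. For the other, $(*)$ applied to the twist of $A$ by $\eta$ shows that $\eta(u_0)$ is a unit. The characters $\chi$ and $\eta$ factor through the same local factor of $\widetilde R_0$. Theorem \ref{integral} therefore implies that $\chi(u_0)$ is a unit, and Lemma \ref{interpret}(i) applies.
\end{proof}

\section{Auxiliary primes}\label{aux}

\subsection{Systems and their limits}

We fix an integer $c$ as in (K$_3$), with $m'=m$.

\begin{definition}
A \emph{system of rank $r$} consists, for each $n\geq1$, of distinct primes $q_{1,n},\dots,q_{r,n}$ that are prime to $cmN$ and congruent to $1$ modulo $2p^n$, together with surjections
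\[\psi_{i,n}:\Gal(\QQ(\mu_{q_{i,n}})/\QQ)\to\ZZ/p^n.\]
We call the $q_{i,n}$ the \emph{auxiliary primes} at stage $n$.
\end{definition}

Note that $\psi_{i,n}(\tau)=0$. We set $R=R_r:=R_0[[\ZZ_p^r]]$ and write $h_1,\dots,h_r$ for the standard generators of $\ZZ_p^r$. The $\psi_{i,n}$ cut out an extension of $\QQ(\mu_{mp^\infty})$ whose Iwasawa algebra is
\[\Lambda_n:=R/(h_1^{p^n}-1,\dots,h_r^{p^n}-1).\]
We apply \S\ref{complexes} and \S\ref{kato} to $\Lambda_n$, with $\Sigma$ equal to $S_n:=S\cup\{q_{1,n},\dots,q_{r,n}\}$.

Let $\fa_n$ be the ideal of $R$ generated by $p^n$, $\gamma^{p^n}-1$ and the $h_i^{p^n}-1$. Consider a sequence of finite diagrams of modules or perfect complexes over the rings $\Lambda_n$. We say that it \emph{converges} to a diagram over $R$ if, for each $n$, the $n$-th term and the limit have isomorphic reductions modulo $\fa_n$. To \emph{pass to a subsequence} is to replace stage $j$ by the reduction of stage $n_j$, for an increasing sequence $(n_j)$.

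Since $|S_n|$ is constant, the cohomology over $\ZZ_{S_n}$ of a fixed finite module has bounded order. So the modules $M_{\Lambda_n}$ have boundedly many generators, and the minimal representatives of the $C_{\Lambda_n}$ have bounded ranks. As each $R/\fa_n$ is finite, a diagonal argument shows that a subsequence converges. The same applies to the other data that we use, including the actions of Frobenius elements at auxiliary primes. We pass to such subsequences without comment. This does not alter any limit already formed.

We thus obtain a perfect complex $C$ over $R$, in degrees $0,1,2$, and an exact sequence
\begin{equation}\label{MY}
M\to H^2(C)\to Y\to0,\qquad Y=Y_{R_0}\otimes_{R_0}R.
\end{equation}
We also obtain a homomorphism $\mu Z:Y\to H^1(C)$. To form it, we take limits of cocycles that represent the images of two generators of $Y$, and of cochains that witness the relations between them. The limit $\mu$ is not a zero-divisor modulo $p$, because $\sigma_c$ has infinite order in $\Gamma$.

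For $r\geq1$ the coinvariants in (C$_3$) are killed by $\delta_0$ and by $h_1-1$ at every stage, and so also in the limit. Thus $C$ is represented by a square matrix at every prime that does not contain both $p$ and $h_1-1$. The notion of regularity and the formula (\ref{adj}) apply to $C$ unchanged.

\subsection{Descent}

Forgetting the last $r-i$ primes gives a system of rank $i$. We write $E_i\in R_{i-1}$ for the limit of the Euler factors (\ref{euler}) at $q_{i,n}$. We call the system \emph{admissible} if no $E_i$ is a zero-divisor.

\begin{lemma}\label{descent}
For an admissible system, $C$ is regular at all minimal primes of $R$, so that $Z=u\cdot b$ with $u=u_r\in Q(R)$. If $r\geq1$, then $u$ lies in the localisation of $R$ at each minimal prime of $(h_r-1)$. Its image in $Q(R_{r-1})$ is the product of $u_{r-1}$ and a unit of $R_{r-1}$.
\end{lemma}

\begin{proof}
We use induction on $r$. Write $C'$ and $Z'$ for the objects attached to the system of rank $r-1$. The localisation triangles at $q_{r,n}$ converge to an exact triangle
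\[ C'\to C\otimes^{\mathbb L}_RR_{r-1}\to\bigl[T_{R_{r-1}}(-1)\xrightarrow{1-\Fr}T_{R_{r-1}}(-1)\bigr]\to,\]
compatible with the maps to $Y$. The last complex lies in degrees one and two and has determinant $E_r$. It is therefore acyclic at the minimal primes of $R_{r-1}$.

It follows that $C$ is regular at each minimal prime of $(h_r-1)$, and hence at each minimal prime of $R$. Since $\mu$ is invertible at the former primes, $u$ is integral at them. The triangle shows that $b$ specialises to $E_r$ times a basis of $\Det^{-1}(C')$. By (\ref{euler}), the map $Z$ specialises to $E_rZ'$. Cancelling $E_r$ gives the last claim.
\end{proof}

\subsection{Primitive complexes}\label{prim}

We fix the valuation ring $O$ of a finite extension of $\QQ_p$ that contains the values of all characters of $\Delta$. We take its residue field $\mathbb F$ so large that the constituents of $T\otimes\mathbb F$ are absolutely irreducible.

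Fix a character $\chi$ of $\Delta$. Write $T_\chi$ for the corresponding twist of $T\otimes O$, and $R^\chi=O[[\Gamma\times\ZZ_p^r]]$ for the corresponding quotient of $R\otimes O$. A superscript $\chi$ denotes base change to this ring.

We modify the complex $R\Gamma_c$ that defines $C^\chi_{\Lambda_n}$ by imposing the unramified local condition, in place of the zero condition, at each $v\in S\setminus\{p\}$. Dualising gives a perfect complex $C_n^\flat$ and an exact triangle
\begin{equation}\label{flat}
C_n^\flat\to C_{\Lambda_n}^\chi\to\bigoplus_{v\in S\setminus\{p\}}L_v\to .
\end{equation}
Here $L_v$ is the dual of the complex given by $1-\Fr_v$ on $(T_\chi^*(1))^{I_v}\otimes\Lambda_n^\chi$, placed in degrees one and two. Up to a unit, its determinant is the Euler factor at $v$. We write $P$ for the product of these Euler factors. Each is a polynomial in $\Fr_v$ with constant term one, and $\Fr_v$ has infinite order in $\Gamma$. So $P$ is not a zero-divisor modulo $p$.

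The inertial invariants are saturated, so the modified complex with finite coefficients has no $H^0$. Hence $C_n^\flat$ again lies in degrees $0,1,2$, and $H^2(C_n^\flat)$ surjects onto $Y_{\Lambda_n}^\chi$. The limit $C^\flat$ is represented by a square matrix at each prime not containing $p$.

Now assume that the system is admissible. By (\ref{flat}), the element $b^\flat:=P^{-1}b^\chi$ is a basis of $\Det^{-1}(C^\flat)$. We fix $y\in T(-1)$ that generates $Y^\chi[1/p]$.

\begin{lemma}\label{w}
The element $\delta_0\,u^\chi\, b^\flat(y)$ lies in the image of $H^1(C^\flat)$.
\end{lemma}

\begin{proof}
Set $H_n:=H^1(C^\chi_{\Lambda_n})$. It is equal to $H^1(C_n^\flat)$ by (\ref{flat}). Applying (K$_4$) to each character of $\Delta\times(\ZZ/p^n)^r$ that extends $\chi$, we find that $w_n:=P^{-1}Z^\chi_{\Lambda_n}(y)$ belongs to $H_n[1/p]$.

Set $s:=\mu P$. Then $sw_n\in H_n$ by (K$_3$). Its class in
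\[H_n/sH_n\subset H^1(\ZZ_{S_n},T_{\Lambda_n^\chi/s})\]
is killed by a power of $p$. The ring $\Lambda_n^\chi/s$ has no $p$-torsion. So the torsion subgroup of the right hand side is a quotient of $H^0(\QQ,T_{\Lambda_n^\chi/s}\otimes\QQ_p/\ZZ_p)$, and this group is killed by $\delta_0$. Since $H_n$ is torsion-free, we obtain $\delta_0w_n\in H_n$. The limit of these classes has image $\delta_0P^{-1}Z^\chi(y)=\delta_0u^\chi b^\flat(y)$.
\end{proof}

For $v=p$ and for each sequence of auxiliary primes, consider the limit of the modules of coinvariants $(T_{\Lambda_n^\chi}(-1))_{G_{\QQ_v}}$. We call a prime $\fp$ of $R^\chi$ \emph{good} if it does not contain $p$ and lies in the support of none of these modules. This is an open condition. For good $\fp$, with residue field $k(\fp)$, we set
\[ h(\fp):=\dim_{k(\fp)}H^2(C^\flat\otimes^{\mathbb L}k(\fp))-1\geq0.\]

\section{Tame height pairings}\label{heights}

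\subsection{Statement of the result}

Fix an admissible system of rank $r\geq1$. For a finite Galois module $X$ at stage $n$ we use two Selmer groups, whose local conditions are dual to each other.
\begin{itemize}
\item[-] $\cS^\dagger(X)\subset H^1(\QQ,X^\dagger)$ consists of the classes that are trivial at $p$ and at the auxiliary primes, and unramified at all other primes. There is no condition at $\infty$.
\item[-] $\cS(X)\subset H^1(\QQ,X)$ consists of the classes that are trivial at $\infty$, and unramified away from $p$ and the auxiliary primes.
\end{itemize}

We consider \emph{points} $x$ of two types. Each comprises a complete discrete valuation ring $\cO$, with uniformiser $\pi$ and fraction field $\cK$, a Galois lattice $W$ over $\cO$, and a character $x:\Gamma\times\ZZ_p^r\to\cO^\times$.

\smallskip
\noindent\emph{Type $0$.} The ring $\cO$ is finite over $O$, one has $W=T_\chi\otimes_O\cO$, and the kernel of $x:R^\chi\to\cO$ is good.

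\smallskip
\noindent\emph{Type $p$.} One has $\cO=\mathbb F[[X]]$ and $W=\overline W\otimes\cO$, where $\overline W$ is an irreducible constituent of some $T_\chi\otimes_O\mathbb F$. The character $x$ is non-trivial on $h_1$. It is also non-trivial on the limit of the decomposition groups at each prime in $S$ and at each sequence of auxiliary primes.
\smallskip

We choose integers $k_n\to\infty$ such that $x$ is defined modulo $\pi^{k_n}$ at stage $n$ and $\pi^{k_n}$ divides $p^n$. Then $D_n:=(W\otimes x)/\pi^{k_n}$ is a Galois module. In this section `bounded' and $O(1)$ always refer to bounds that are independent of $n$.

For both types, $H^0(\QQ_v,D_n^\dagger)$ is bounded when $v$ is $p$ or is auxiliary. In type $p$ all local cohomology at $v\in S\setminus\{p\}$ is also bounded, since $1+X\cO$ is torsion-free. In type $p$ we write $M_{\overline W}$ for the limit module over $\mathbb F[[\Gamma\times\ZZ_p^r]]$ that is defined as $M$ is, with $\overline W$ in place of $T$.

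Let $B$ be $\cO$ or $\cO[\epsilon]$ with $\epsilon^2=0$, and let $\tilde x$ be a $B$-valued character that lifts $x$. We set
\[ h(\tilde x):=\begin{cases}
\dim_\cK H^2(C^\flat\otimes^{\mathbb L}_{\tilde x}B[1/\pi])-\dim_\cK B[1/\pi]&\text{in type }0,\\
\dim_\cK\bigl(M_{\overline W}\otimes_{\tilde x}B[1/\pi]\bigr)&\text{in type }p.\end{cases}\]
The dualities in (C$_1$) and (C$_2$), together with the bounds above, give
\begin{equation}\label{length}
\len_\cO\,\cS^\dagger\bigl((W\otimes\tilde x)/\pi^j\bigr)=j\cdot h(\tilde x)+O(1)\qquad(j\leq k_n).
\end{equation}
The term subtracted in type $0$ accounts for $H^0(\RR,-)$.

In type $0$ we set $t:=2$ and $g_*:=g_0$. In type $p$ we set $t:=1$ and let $g_*=g_{*,n}$ be an element of inertia at $q_{1,n}$ that maps to $h_1$. In both cases $g_*$ fixes $\mu_{p^\infty}$, and $g_*-1$ acts on $W\otimes x$ by a fixed matrix of non-zero determinant.

\begin{proposition}\label{key}
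Suppose that $h(x)\geq1$. Then the system can be enlarged to an admissible system of rank $r+t$ with the following properties.
\begin{itemize}
\item[(i)] The Frobenius elements of the new primes have the same limit as $g_*$ in $\mathrm{GL}(T)\times\Delta\times\Gamma\times\ZZ_p^r$.
\item[(ii)] For $\lambda\in\cO^t$, let $x_\lambda$ be the $\cO[\epsilon]$-valued character that extends $x$ and sends $h_{r+j}$ to $1+\epsilon\lambda_j$. If $\lambda\neq0$, then $h(x_\lambda)<2h(x)$.
\end{itemize}
\end{proposition}

Property (i) implies admissibility. Indeed, when the new variables are set equal to one, the new Euler factors become $\delta_0$ in type $0$ and $(1-h_1^{-1})^2$ in type $p$. It also implies that the local cohomology at the new primes is bounded. So $x$, extended trivially, is a point of the same type for the larger system, with the same value of $h$.

\subsection{The proof of Proposition \ref{key}}

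Set $h:=h(x)$ and $B_n:=\cO/\pi^{k_n}$. We identify $D_n^\dagger$ with $\Hom_\cO(D_n,B_n(1))$ and write $\langle\,,\rangle$ for the pairing.

\subsubsection{The choice of classes}\label{classes}

Let $d$ be the rank of $\tau-1$ on $W\otimes\cK$. By (\ref{length}) and the Greenberg-Wiles formula \cite[(8.7.9)]{NSW}, the module $\cS(D_n/\pi^j)$ has length $j(h+d)+O(1)$. Up to groups of bounded order it is the $\pi^j$-torsion of $\cS(D_n)$. Since this holds for all $j\leq k_n$, the module $\cS(D_n)$ has $h+d$ cyclic summands of length $k_n-O(1)$. In the same way $\cS^\dagger(D_n)$ has $h$ such summands.

One has $h+d\geq t$, since $d=1$ in type $0$. We choose a cocycle $\varphi_n$ that generates such a summand of $\cS^\dagger(D_n)$, and cocycles $\kappa_{1,n},\dots,\kappa_{t,n}$ that generate $t$ such summands of $\cS(D_n)$. We multiply the $\kappa_{i,n}$ by $\det(g_*-1)$. The expression $(g_*-1)^{-1}\kappa_{i,n}(g)$ then has a definite meaning, by means of the adjugate.

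Let $U$ be the absolute Galois group of $\QQ^{\ab}(A[p^\infty])$. Restriction to $U$ has bounded kernel on $H^1(\QQ,D_n)$ and on $H^1(\QQ,D_n^\dagger)$. In type $0$ this follows from (\ref{J}). In type $p$ it holds because $g_*$ is central in $G_\QQ/U$ and acts by a fixed scalar different from $1$.

The class of $\varphi_n\cup\kappa_{i,n}$ in $H^2(\QQ,B_n(1))$ is everywhere locally trivial, and hence is zero. We choose cochains $\varepsilon_{i,n}$ with
\[ d\varepsilon_{i,n}=\varphi_n\cup\kappa_{i,n}.\]

\subsubsection{The obstruction to lifting}\label{obstruction}

We work at a fixed stage and omit the indices $i$ and $n$. Let $a:G_\QQ\to B_n$ be a homomorphism with $a(\tau)=0$. Suppose that it ramifies only at new primes $q$, at which $\varphi$, $\kappa$ and $\varepsilon$ are unramified and Frobenius acts on $D_n$ as $g_*$ does.

Suppose also that $\varphi$ lifts to a cocycle $\varphi+\epsilon\varphi'$ for the first order twist by $a$, and that the lift satisfies the local conditions of $\cS^\dagger$. With a suitable choice of sign for $a$, one has $d\varphi'=a\cup\varphi$. Then
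\[\omega:=\varphi'\cup\kappa+a\cup\varepsilon\]
is a $2$-cocycle, and so $\sum_v\inv_v(\omega)=0$. We compute these invariants.

At a place $v$, write $\varphi=\varphi_v+d\alpha$ and $\kappa=\kappa_v+d\beta$ with $0$-cochains $\alpha$ and $\beta$. Set
\[\varphi_v':=\varphi'+a\cup\alpha,\qquad\varepsilon_v:=\varepsilon-\alpha\cup\kappa+\varphi_v\cup\beta.\]
Then $d\varphi'_v=a\cup\varphi_v$ and $d\varepsilon_v=\varphi_v\cup\kappa_v$, and $\omega$ is locally cohomologous to $\varphi'_v\cup\kappa_v+a\cup\varepsilon_v$. There are four cases.

\begin{itemize}
\item[(a)] If $v=\infty$, we take $\kappa_v=0$. Since $a(\tau)=0$, the invariant is zero.
\item[(b)] If $v$ is $p$ or an old auxiliary prime, we take $\varphi_v=0$. Then $e_v:=\varepsilon_v$ is a cocycle. The lift is trivial at $v$, so the class of $\varphi_v'$ comes from the bounded group $H^0(\QQ_v,D_n^\dagger)$. Up to bounded torsion, the invariant is thus $\inv_v(a\cup e_v)$.
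\item[(c)] If $v$ is a new prime, we take $\alpha=0$ and $\kappa_v=0$. The invariant is $\inv_v(a\cup e_v)$, where $e_v:=\varepsilon+\varphi\cup\beta$ is an unramified cocycle.
\item[(d)] At any other prime we take $\varphi_v$ and $\kappa_v$ to be inflated from the unramified quotient. Since $a$ and the lift are unramified, $\varphi_v'$ is also inflated after changing it by a coboundary. The unramified quotient has cohomological dimension one. So $\varphi_v\cup\kappa_v=d\varepsilon_v^0$ with $\varepsilon^0_v$ inflated, and the inflated cocycle $\varphi_v'\cup\kappa_v+a\cup\varepsilon_v^0$ is a coboundary. The invariant is $\inv_v(a\cup e_v)$, where $e_v:=\varepsilon_v-\varepsilon_v^0$.
\end{itemize}

In cases (b) and (d) the classes $e_v\in H^1(\QQ_v,B_n(1))$ are independent of $a$. They are unramified outside a finite set $\Sigma_n$, which we take to contain $S_n$. These two cases contribute $\sum_{v\in\Sigma_n}a(\Fr_v)\,\mathrm{ord}_v(e_v)$.

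Now fix a generator $\zeta$ of $\mu_{p^n}$, and use it to identify $B_n(1)$ with $B_n$. Let $g\in g_*U$. Choose a finite Galois extension of $\QQ$ that contains $\mu_{2mp^n}$ and the $p^n$-th roots of the primes in $\Sigma_n$, and through which $T/p^n$, the old characters and all our cochains factor. By the Chebotarev density theorem there are infinitely many primes $\mathfrak q$ of this field with Frobenius $g$. If $q$ lies below $\mathfrak q$, then $q\equiv1\pmod{2p^n}$. We define a surjection $\psi:\Gal(\QQ(\mu_q)/\QQ)\to\ZZ/p^n$ by
\begin{equation}\label{psi}
\zeta^{\psi(\sigma_l)}\equiv l^{(q-1)/p^n}\pmod{\mathfrak q}.
\end{equation}

For $v\in\Sigma_n$, the element $\psi(\Fr_v)$ is the value at $g$ of the Kummer character of $v$. By the tame reciprocity law, $\inv_q(\psi\cup e_q)=\pm e_q(g)$ with a universal sign. So the total contribution of $\psi$ is
\[ H(g,\kappa):=\pm\Bigl(\varepsilon(g)+\bigl\langle\varphi(g),\,g(g-1)^{-1}\kappa(g)\bigr\rangle\Bigr)+\ell_\kappa(g),\]
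where $\ell_\kappa$ is a homomorphism on $G_{\QQ(\mu_{p^\infty})}$ that does not depend on $q$. This is the height pairing of $\varphi$ and $\kappa$ with respect to $\psi$.

We have shown the following. Let $\psi_1,\dots,\psi_t$ be obtained in this way from $g_1,\dots,g_t\in g_*U$, with distinct primes. If $\varphi$ lifts along $a=\sum_j\lambda_j\psi_j$, then
\begin{equation}\label{vanish}
\sum_j\lambda_jH(g_j,\kappa_i)=0\quad\text{up to bounded torsion, for each }i.
\end{equation}
The same conclusion holds if only $\pi^e\varphi$ lifts, for a fixed $e$.

\subsubsection{Non-vanishing}\label{nonvanishing}

Fix a non-principal ultrafilter on the set of stages. Since $\cO$ is compact, we can take limits along it of the values of our functions on sequences of Galois elements. The group $G_\QQ^{\mathbb N}$ then acts on $D:=W\otimes\cK$ and on $D^*(1)$, and both representations are absolutely irreducible. We obtain limits $\varphi$, $\kappa_i$, $\varepsilon_i$ and $H$, and we extend $H$ linearly in $\kappa$.

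Let $\kappa$ be a non-trivial $\cK$-linear combination of the $\kappa_i$, and let $\varepsilon$ be the same combination of the $\varepsilon_i$. We claim that $H(g_*\nu,\kappa)\neq0$ for some $\nu\in U^{\mathbb N}$.

Suppose not. If $g$ and $g'$ fix $\mu_{p^\infty}$, then
\[\varepsilon(gg')=\varepsilon(g)+\varepsilon(g')-\langle\varphi(g),g\kappa(g')\rangle.\]
The functions $\varphi$, $\kappa$ and $\ell_\kappa$ are homomorphisms on $U^{\mathbb N}$, and so vanish on commutators. For $\nu,\nu'\in U^{\mathbb N}$ we therefore have
\[0=H(g_*[\nu,\nu'],\kappa)-H(g_*,\kappa)=\pm\bigl(\langle\varphi(\nu),\kappa(\nu')\rangle-\langle\varphi(\nu'),\kappa(\nu)\rangle\bigr).\]

Thus the pairs $(\varphi(\nu),\kappa(\nu))$ span a stable isotropic subspace of the symplectic space $D^*(1)\oplus D$. By \S\ref{classes}, neither $\varphi$ nor $\kappa$ vanishes on $U^{\mathbb N}$. So, by irreducibility, this subspace projects onto both factors. It is therefore the graph of an equivariant isomorphism $D\to D^*(1)$, and the corresponding bilinear form on $D$ is symmetric.

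In type $p$ this is impossible, because $g_*$ acts on $D$ and $D^*(1)$ by mutually inverse scalars of infinite order.

In type $0$ we restrict to constant sequences. Then $G_\QQ$ acts on $V\otimes\cK$ by similitudes of a binary quadratic form. The ratio of the determinant to the multiplier is a character of order at most two. It is the square of the character by which $V$ is twisted, or the inverse of that square, and so it is trivial on $\tau$. On its kernel, $G_\QQ$ acts through the commutative group of proper similitudes. Hence $V$ has abelian image over a real field of degree at most two. But $V$ is absolutely irreducible over every real number field, by \cite{Serre} if $A$ has no complex multiplication, and because the field of complex multiplication is imaginary otherwise. This proves the claim.

\subsubsection{Conclusion}

By the claim, we can choose $g_1,\dots,g_t\in g_*U^{\mathbb N}$ for which the matrix $(H(g_j,\kappa_i))$ is invertible over $\cK$. We pass to a subsequence along which its entries are ordinary limits, and add the primes and characters given by (\ref{psi}). Property (i) then holds.

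Suppose that $h(x_\lambda)\geq2h$. We apply (\ref{length}) to the enlarged system. The group $\cS^\dagger$ for $x_\lambda$ has length at least $2hk_n-O(1)$. The kernel of its reduction map to $\cS^\dagger(D_n)$ has length at most $hk_n+O(1)$. So the reduction map has bounded cokernel, and $\pi^e\varphi_n$ lifts for some fixed $e$. Taking the limit of (\ref{vanish}) gives $\lambda=0$. This proves (ii). \qed

\section{The proof of Theorem \ref{integral}}\label{proof}

\subsection{The choice of a system}

\begin{lemma}\label{choice}
There is an admissible system of rank $r\geq1$ with the following properties.
\begin{itemize}
\item[(i)] $M_\fp=0$ for every prime $\fp$ of $R$ of height one that contains $p$.
\item[(ii)] For each $\chi$, every prime of $R^\chi$ of height one that does not contain $p$ is good.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $q_{1,n}$ with Frobenius $g_0$ on the field cut out by $T/p^n$, $\mu_{2mp^n}$ and $p^{1/p^n}$, and define $\psi_{1,n}$ by (\ref{psi}). Then $E_1=\delta_0$, so this system is admissible. By the choice of $g_0$, the limit of $\psi_{1,n}(\Fr_p)$ is non-zero.

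We first check (ii) for every admissible enlargement of this system. The coinvariants at the $i$-th auxiliary primes are killed by $h_i-1$. They are also killed by an Euler factor which is non-zero modulo $h_i-1$, because it specialises to $E_i$. At a point in the support of the coinvariants at $p$, the restriction of the character to $G_{\QQ_p}$ is one of at most two given characters. The limiting image of $G_{\QQ_p}$ in $\Gamma\times\ZZ_p^r$ has rank two. So all of these supports have codimension at least two in $\mathrm{Spec}\,R^\chi[1/p]$.

We now arrange (i). Consider the admissible enlargements, together with the characters $x$ that satisfy the conditions of type $p$. Such pairs exist: in rank one we may take $\gamma\mapsto1+X$ and $h_1\mapsto1+X^e$ with $e$ large. Choose a pair that minimises
\[\sum_{\overline W}\dim_\cK(M_{\overline W}\otimes_x\cK),\]
where $\overline W$ runs over the finitely many constituents of the modules $T_\chi\otimes_O\mathbb F$.

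Suppose that the term for some $\overline W$ is positive, and enlarge the system by Proposition \ref{key}. Extend $x$ by $h_{r+1}\mapsto1+X'$, and base change the new limit modules to $\mathbb F[[X,X']]$. By Proposition \ref{key}(i), their fibres at the prime $(X')$ have the same dimensions as before. By Proposition \ref{key}(ii), the module for $\overline W$ is not free at $(X')$. So the sum of the generic ranks is strictly smaller than the displayed sum. For large $e$ the specialisation $X'=X^e$ attains the generic ranks and satisfies the conditions of type $p$. This contradicts minimality.

All of the terms are therefore zero. The functor $H^1_{c,f}$ is exact in the middle, so (C$_2$) shows that $M\otimes\cK=0$ for the homomorphism $R\to\cK$ given by $x$ and any character $\Delta\to\mathbb F^\times$. Every prime of height one that contains $p$ lies in the kernel of such a homomorphism. Nakayama's Lemma now gives (i).
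\end{proof}

\subsection{Primes of residue characteristic $p$}

\begin{proposition}\label{charp}
For a system as in Lemma \ref{choice} and a prime $\fp\ni p$ of height one, $u$ belongs to $\widetilde R_\fp$.
\end{proposition}

\begin{proof}
Neither $\mu$ nor $h_1-1$ lies in $\fp$. So $C_\fp$ is represented by a square matrix $\phi$, and $Z$ maps $Y_\fp$ into $\ker(\phi)$. By Lemma \ref{choice}(i) and (\ref{MY}), one has $\mathrm{cok}(\phi)=Y_\fp$. We may remove an identity block from $\phi$ and so assume that it is minimal.

If we are not in the split case, then $Y_\fp$ is free of rank one. So $\phi$ is the zero matrix of size one.

In the split case one has $Y_\fp=R_\fp/(1-\tau)\oplus R_\fp/(1+\tau)$. This module needs two generators, and its module of relations needs two generators. After a change of bases we therefore have
\[\phi=\begin{pmatrix}1-\tau&0\\0&1+\tau\end{pmatrix},\qquad
\adj(\phi)=\begin{pmatrix}1+\tau&0\\0&1-\tau\end{pmatrix}.\]
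Since $R$ is flat over $\ZZ_2[\tau]$, the kernel of $1\mp\tau$ on $R_\fp$ is $(1\pm\tau)R_\fp$.

In both cases $\adj(\phi):Y_\fp\to\ker(\phi)$ is bijective. By (\ref{adj}), it follows that $uY_\fp\subset Y_\fp$. The ring of elements of $Q(R_\fp)$ with this property is $\widetilde R_\fp$.
\end{proof}

\subsection{Primes of residue characteristic zero}

\begin{proposition}\label{char0}
For every admissible system of positive rank, every $\chi$ and every good prime $\fp$ of $R^\chi$ of height one, $u^\chi$ belongs to $R^\chi_\fp$.
\end{proposition}

\begin{proof}
We use induction on $h(\fp)$, for all systems at once. If $h(\fp)=0$, then $H^2(C^\flat)_\fp=Y^\chi_\fp$. So $b^\flat(y)$ is a basis of $H^1(C^\flat)_\fp$, and Lemma \ref{w} gives the claim.

Suppose that $h:=h(\fp)\geq1$. The ring $R^\chi[1/p]$ is Jacobson, so it has a good maximal ideal containing $\fp$ at which the value of $h$ is the same. This ideal defines a point $x$ of type $0$. We enlarge the system by Proposition \ref{key}. Let $\mathcal R$ be the localisation of $R^\chi_{r+2}$ at $x$, where $x(h_{r+1})=x(h_{r+2})=1$. This is a regular local ring, and all of its primes are good. Over $\mathcal R$ the new primitive complex is represented by a square matrix $\phi$ of size $h+1$, with entries in the maximal ideal.

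Let $\fp'=(\varpi)$ be a prime of $\mathcal R$ of height one. We claim that $h(\fp')<h$. If not, then $\varpi$ divides every entry of $\phi$. The element $x_\lambda(\varpi)$ of $\epsilon\cK$ depends linearly on $\lambda\in\cO^2$, so it vanishes for some $\lambda\neq0$. For this $\lambda$ one has $x_\lambda(\phi)=0$, and so $h(x_\lambda)=2h$. This contradicts Proposition \ref{key}(ii).

By induction, $u_{r+2}^\chi$ is integral at every prime of $\mathcal R$ of height one. It therefore belongs to $\mathcal R$. Applying Lemma \ref{descent} twice, we find that $u^\chi$ lies in the localisation of $R^\chi$ at $x$. This ring is contained in $R^\chi_\fp$.
\end{proof}

\subsection{Completion of the proof}

Take a system as in Lemma \ref{choice}. The ring $\widetilde R$ is finite and free over the normal domain $\Omega:=\ZZ_p[[\Gamma\times\ZZ_p^r]]$. It is thus the intersection of its localisations at the primes of $\Omega$ of height one.

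By Proposition \ref{charp}, $u$ lies in the localisation at $p\Omega$. By Lemma \ref{choice}(ii) and Proposition \ref{char0}, it lies in all of the others, since $(R\otimes O)[1/p]$ is the product of the rings $R^\chi[1/p]$. Hence $u\in\widetilde R$. Applying Lemma \ref{descent} $r$ times gives $u_0\in\widetilde R_0$. \qed

\end{document}
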